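\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,esint}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\I}{\mathbb I}
\newcommand{\cE}{\mathcal E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cR}{\mathcal R}
\newcommand{\fs}{\mathfrak s}
\newcommand{\e}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\tr}{tr}

\title[Euler--Riesz equations with large data]{Global finite-energy solutions of the Euler--Riesz and Euler--Poisson equations for arbitrary large data}
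\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\allowdisplaybreaks

\begin{abstract}
We prove that the compressible Euler--Riesz equations in $\R^2$ and $\R^3$ have a global weak solution, whose energy never exceeds its initial value, for every initial datum of finite mass and energy. No smallness, symmetry, regularity or absence of vacuum is assumed. The force $\pm\nabla(-\Delta)^{-\sigma/2}\rho$ may be attractive or repulsive, with $1<\sigma<2$ in the plane and $3/2\le\sigma\le2$ in space, and every mass-subcritical adiabatic exponent $\gamma\le1+2/d$ is allowed. In particular, the Euler--Poisson equations for gaseous stars with $4/3<\gamma\le5/3$ are globally solvable for all finite-energy data. This removes the existence hypothesis from the nonlinear stability theorem for Lane--Emden stars under non-radial perturbations.
\end{abstract}

\maketitle
\tableofcontents

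\section{Introduction}

This paper concerns the Cauchy problem with large data for the Euler--Riesz equations
\begin{equation}\label{ER}
\begin{aligned}
&\pa_t\rho+\nabla\cdot m=0,\qquad (x,t)\in\R^d\times\R_+,\\
&\pa_t m+\nabla\cdot\Big(\frac{m\otimes m}{\rho}\Big)+\nabla\rho^\gamma=\lambda\rho\nabla\Lambda^{-\sigma}\rho ,
\end{aligned}
\end{equation}
with $(\rho,m)|_{t=0}=(\rho_0,m_0)$. The unknowns are the density $\rho$ and the momentum $m=\rho u$. The operator $\Lambda^{-\sigma}=(-\Delta)^{-\sigma/2}$ is convolution with $K(x)=c_{d,\sigma}|x|^{\sigma-d}$. The force is attractive if $\lambda=1$ and repulsive if $\lambda=-1$. For $d=3$ and $\sigma=2$, \eqref{ER} is the Euler--Poisson system of a gaseous star or of a plasma. As in \cite{CJL}, we call $\sigma=1$ the Manev exponent and speak of sub-Manev forces for larger $\sigma$. The energy is
\[
E(\rho,m)=E_c(\rho,m)+W(\rho),\qquad E_c=\int\Big(\frac{|m|^2}{2\rho}+\frac{\rho^\gamma}{\gamma-1}\Big)dx,\qquad W(\rho)=-\frac\lambda2\int\rho\,K*\rho\,dx .
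\]

Global smooth solutions are known in perturbative regimes. For a small density and an expanding velocity they were constructed by Danchin and Ducomet \cite{DD} and, for all $0<\sigma<2$, by Choi, Jung and Lee \cite{CJL}. For irrotational perturbations of a constant state, see \cite{Guo,CJL2}. Large smooth solutions can break down in finite time \cite{CJ}, so a global theory for general data has to be a theory of weak solutions.

Such a theory exists under spherical symmetry. Finite-energy radial solutions were obtained by compensated compactness by Chen, He, Wang and Yuan \cite{CHWY} for the Euler--Poisson system, and by Carrillo, Charles, Chen and Yuan \cite{CCCY1,CCCY2} for Riesz forces with $\sigma>1$. Without symmetry, one can work with dissipative solutions, which satisfy the equations only up to defect measures; see \cite{BFH}, and \cite{Cha} for \eqref{ER}. Convex integration, introduced for fluids by De Lellis and Sz\'ekelyhidi (see \cite{DS}), gives true weak solutions. For systems with a Poisson force it has produced solutions that either gain energy at $t=0$ or start from specially constructed data \cite{DFM}. For the compressible Euler equations, solutions with an energy inequality exist for a dense set of data \cite{CVY,BM}. For the incompressible Euler equations on the torus, the corresponding density theorem \cite{SW} has very recently been improved to existence for every $L^2$ datum \cite{Inc}.

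To our knowledge, it has remained open whether \eqref{ER} has a weak solution obeying the energy inequality for general data in any dimension $d\ge2$, even for a short time and even for $\sigma=2$. For this reason, Rein's theorem on the stability of gaseous stars \cite{Rein} assumes that solutions exist. We settle the question in a range of exponents that contains all stable polytropic stars with $\gamma\le5/3$.

\subsection{Main results}
Fix a mass $M>0$. A \emph{state} is a pair $(\rho,m)$ with $\rho\ge0$, $\int\rho=M$ and $E_c(\rho,m)<\infty$; in particular $m=0$ a.e.\ on $\{\rho=0\}$. We make the following assumptions throughout.
\begin{enumerate}
\item[($\mathcal A$1)] Either $d=2$ and $1<\sigma<2$, or $d=3$ and $\frac32\le\sigma\le2$.
\item[($\mathcal A$2)] $\dfrac{3d}{d+2\sigma}<\gamma\le1+\dfrac2d$.
\item[($\mathcal A$3)] If $\lambda=1$, then either $\gamma>2-\frac\sigma d$, or $\gamma=2-\frac\sigma d$ and $(\gamma-1)C_*M^{\sigma/d}<1$.
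\end{enumerate}
Here $C_*$ is the best constant in the Hardy--Littlewood--Sobolev type inequality $|W(\rho)|\le C_*M^{\sigma/d}\int\rho^{2-\sigma/d}$. Thus ($\mathcal A$3) is the usual subcriticality condition. It guarantees that an upper bound for $E$ gives an upper bound for $E_c$.

The force is understood in the symmetrized form
\begin{equation}\label{force}
\la B(\rho),\varphi\ra=\frac\lambda2\iint\nabla K(x-x')\cdot\big(\varphi(x)-\varphi(x')\big)\rho(x)\rho(x')\,dx\,dx' .
\end{equation}
The integral converges absolutely for every state, and $B(\rho)=\lambda\rho\nabla\Lambda^{-\sigma}\rho$ whenever $\rho\,(|\nabla K|*\rho)\in L^1_{\rm loc}$.

\begin{definition}
A \emph{weak solution} is a family of states $(\rho,m)(t)$, weakly continuous in $L^\gamma\times L^{2\gamma/(\gamma+1)}$, that satisfies \eqref{ER} in distributions. It is \emph{admissible} if $E(\rho(t),m(t))\le E(\rho(0),m(0))$ for every $t\ge0$.
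\end{definition}

\begin{theorem}\label{main}
Assume {\rm($\mathcal A$1)--($\mathcal A$3)}. Every state $(\rho_0,m_0)$ is the initial value of an admissible weak solution of \eqref{ER} on $\R^d\times[0,\infty)$.
\end{theorem}

\begin{corollary}[gaseous stars]\label{stars}
Let $d=3$, $\sigma=2$, $\lambda=1$ and $\frac43<\gamma\le\frac53$, and let $\rho_*$ be the Lane--Emden star of mass $M$. For every $\epsilon>0$ there is $\epsilon'>0$ with the following property. Each state with $\|\rho_0-\rho_*\|_{L^\gamma}+\int|m_0|^2/\rho_0<\epsilon'$ has a global admissible weak solution, and every such solution satisfies
\[
\inf_{y\in\R^3}\|\rho(t)-\rho_*(\cdot-y)\|_{L^\gamma}+\int\frac{|m(t)|^2}{\rho(t)}\,dx<\epsilon\qquad\text{for all }t\ge0 .
\]
\end{corollary}

The stability estimate is Rein's; the new part is the existence of the solutions to which it applies.

We describe the proof of Theorem \ref{main}. A subsolution satisfies \eqref{ER} with an additional nonnegative stress, whose energy is included in a total energy $\cE(t)$. We call $E_0-\cE(t)$ its \emph{deficit}, where $E_0$ is the initial energy. Subsolutions with nonnegative deficit always exist. If the deficit is positive at all times after $T_*$, we regularize the subsolution and turn it into a solution by convex integration. This general route is that of \cite{SW,CVY}, and the role of the condition $\gamma\le1+2/d$ is the same as in \cite{CVY}.

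Suppose that a subsolution conserves the energy $E$ exactly up to the time $T_*$. Then $E<E_0$ at some times $t_n\downarrow T_*$. Restarting the evolution at $t_n$, a device familiar from the theory of dissipative solutions \cite{BFH}, creates a deficit after $t_n$. But it also discards the deficit created by the later restarts. Without a force one could average the restarts, since subsolutions would form a convex set. The Riesz force destroys this convexity. Averaging leaves a nonlocal stress of no definite sign, whereas oscillations only produce nonnegative stresses.

Our main step, Proposition \ref{key}, is a substitute for convexity. We let a small fraction of the fluid restart, and we keep the rest on its original trajectory. This rests on three observations.
\begin{enumerate}
\item[(i)] If each restarted portion is spread into a cloud of Galilean translates, the excess pressure of the cloud dominates the short-range part of the error \emph{pointwise}.
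\item[(ii)] The long-range part can be cancelled by recoil: a little more mass is ejected with a suitable velocity. The ejected mass forms new clouds, and we obtain a branching process.
\item[(iii)] The process does not explode. A cloud with large variance is collapsed, which releases energy. A cloud with small variance forces an $H^1$ bound for $\rho^{\gamma/2}$, averaged at the scale of the cloud, of the order of the inverse age of the cloud. This bound makes the ejection rate integrable in time.
\end{enumerate}
The bound in (iii) is a finite-difference form of the classical estimate for the Galilean vector field $t\nabla$.

\begin{remark}
We comment on the scope of Theorem \ref{main}.
\begin{enumerate}
\item[(i)] Under ($\mathcal A$1) one has $\frac{3d}{d+2\sigma}\le2-\frac\sigma d$. Hence all mass-subcritical exponents $\gamma\le1+\frac2d$ are covered, for both signs and every mass. For the Euler--Poisson system the theorem also covers stars with $\gamma=\frac43$ below the Chandrasekhar mass, and plasmas with $\frac97<\gamma\le\frac53$.
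\item[(ii)] An admissible solution on $[0,T)$, for instance a classical one, has a weak limit at $T$ that is a state of energy at most $E_0$. It can therefore be continued past any singularity.
\item[(iii)] We do not claim uniqueness, monotonicity of the energy, or a local energy inequality. We also do not claim that the solutions are vanishing viscosity limits, as the radial solutions of \cite{CHWY,CCCY1} are. The cases $\sigma\le1$, $\gamma>1+\frac2d$, and $\sigma<\frac32$ in three dimensions are not treated.
\end{enumerate}
\end{remark}

\subsection{Organization of the paper}
Section \ref{sec2} collects estimates for the Riesz force and basic facts on subsolutions. Section \ref{sec3} contains the branching construction. In Section \ref{sec4} we pass from subsolutions to solutions and prove the main results. Two auxiliary lemmas are proved in the appendices.

\section{Preliminaries}\label{sec2}

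We write $\tau_yf=f(\cdot-y)$ and $\la y\ra=(1+|y|^2)^{1/2}$. For a kernel $\phi$ we put $\phi_r=r^{-d}\phi(\cdot/r)$. To a density $\rho$, with any index, we associate
\[
n=\rho^{\gamma/2}
\]
with the same index. Constants $c,C>0$ depend only on $d,\sigma,\gamma,M$ and on a bound for the energies of the states involved. Set
\[
b=\frac{d(2-\gamma)}{2\gamma},\qquad \e=\sigma-2b,\qquad \delta=\frac\e2,\qquad \omega(y)=|y|^{\delta-d}\mathbf 1_{\{|y|\le4\}} .
\]
By ($\mathcal A$2) we have $1<\gamma\le2$ and $\e>0$, and we can fix $\beta\in(0,1)$ such that
\begin{equation}\label{beta}
\frac{d(3-\gamma)}{2\gamma}-(\sigma-1)\le\beta .
\end{equation}

\subsection{Estimates for the Riesz force}
By homogeneity,
\[
K=\int_0^\infty K^s\,\frac{ds}s,\qquad K^s=s^\sigma G_s,
\]
for a suitably normalized radial function $0\le G\in C_c^\infty(B_1)$ that is constant near $0$. Let $K_{<r}$ and $K_{>r}$ be the parts of the integral with $s<r$ and $s>r$. We use the same indices for the corresponding parts of $W$, of $B$, and of the stress $S=\int_0^\infty S^s\,ds/s$ defined next. Put
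\[
X_s(f)(x)=\frac1s\int_{B_{4s}}|y|^{1-d}|f(x-y)|\,dy,\qquad Y_s(f)(x)=\fint_{B_{4s}}|f(x-y)|\,dy\le CX_s(f)(x).
\]

It is known that the Riesz force is the divergence of a symmetric tensor \cite{AGT}. We need a tensor that is controlled by spatial averages. It is constructed in Appendix \ref{appA}.

\begin{lemma}\label{stress}
There is a quadratic map $f\mapsto S^s[f]$ into symmetric matrix fields, commuting with translations, such that
\[
B^s(f)=\nabla\cdot S^s[f],\qquad \int\tr S^s[f]=-\frac\lambda2\int f\,(x\cdot\nabla K^s)*f,\qquad |S^s[f]|\le Cs^\sigma X_s(f)Y_s(f).
\]
If $f=h_1-h_2$ with $h_1\in L^1_{\rm loc}$ and $h_2=\tau_yh_1$, then
\begin{equation}\label{cancel}
|S^s[f]|\le Cs^\sigma\min\{1,|y|/s\}\,X_s(f)\,Y_s(|h_1|+|h_2|).
\end{equation}
\end{lemma}

\begin{lemma}\label{est}
Let $\rho_1,\rho_2\ge0$ be bounded in $L^1\cap L^\gamma$, and put $f=\rho_1-\rho_2$ and $g=n_1-n_2$.
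\begin{enumerate}
\item[(i)] Pointwise, $X_s(f)\le Cs^{-b}(\omega_s*g^2)^{1/2}$ and $|S_{<r}[f]|\le Cr^\e\,\omega_r*g^2$.
\item[(ii)] $|W^r(f)|+|W_{<r}(f)|+\|S_{<r}[f]\|_{L^1}\le Cr^\e\|g\|_{L^2}^2$.
\item[(iii)] $|W^s(f)|+\|S^s[f]\|_{L^1}\le C\min\{s^\e,s^{\sigma-d}\}$. If $\rho_2=\tau_y\rho_1$, the right side may be multiplied by $\min\{1,|y|/s\}$.
\item[(iv)] Let $H\ge1$, and suppose $\|\tau_yn_i-n_i\|_{L^2}\le Hr$ for $|y|\le r$ and $i=1,2$. Then
\[
\|\nabla K_{>r}*f\|_{L^2(\rho_1dx)}\le CH^\beta\|g\|_{L^2}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $U=n_1+n_2$, which is bounded in $L^2$. We have $|f|\le CU^{(2-\gamma)/\gamma}|g|$. By H\"older's inequality,
\begin{equation}\label{holder}
\|f\|_{L^\gamma}\le C\|g\|_{L^2},\qquad \fint_{B_t(x)}|f|\le Ct^{-b}\Big(\fint_{B_t(x)}g^2\Big)^{1/2}.
\end{equation}
For $t\le4s$ the last average is at most $C(s/t)^\delta\,\omega_s*g^2(x)$. Since $b+\delta/2<\sigma/2\le1$, a dyadic sum in $t$ gives the bound for $X_s(f)$. Hence $|S^s[f]|\le Cs^\e\omega_s*g^2$. As $\omega_s\le(r/s)^\delta\omega_r$ for $s\le r$, integration in $s$ proves (i).

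Parts (ii) and (iii) follow from (i), Lemma \ref{stress}, \eqref{holder} and Young's inequality. Indeed, averaging at scale $s$ maps $L^\gamma$ to $L^{\gamma'}$ with norm $Cs^{-2b}$, and $L^1$ to $L^\infty$ with norm $Cs^{-d}$.

For (iv), let $\phi$ be a probability density that is the square of a radial function in $C_c^\infty(B_1)$. Put $Z=(\phi_r*U^2)^{1/2}$ and $\tilde g=(\phi_r*g^2)^{1/2}$. With $\xi=\phi_r*U(x)\le Z(x)$ we have $2Z\nabla Z(x)=\nabla\phi_r*(U^2-\xi^2)(x)$. The Cauchy--Schwarz inequality gives
\[
|\nabla Z(x)|^2\le Cr^{-2}\fint_{B_r}|U(x-y)-\phi_r*U(x)|^2dy .
\]
Thus $\|\nabla Z\|_{L^2}\le CH$. Also $\|Z\|_{L^2}\le C$, $\|\tilde g\|_{L^2}=\|g\|_{L^2}$, and
\[
\phi_r*\rho_1\le Z^{2/\gamma},\qquad \phi_r*|f|\le CZ^{(2-\gamma)/\gamma}\tilde g .
\]
We have $|\nabla K_{>r}|\le C(|x|+r)^{\sigma-1-d}$, and this majorant changes by a bounded factor under shifts of length $2r$. When we estimate with it, we may therefore replace $\rho_1$ and $|f|$ by $\phi_r*\rho_1$ and $\phi_r*|f|$. After that we bound the majorant by
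\[
C|x|^{\sigma'-1-d}+C\la x\ra^{\sigma-1-d},\qquad \sigma'=\min\Big\{\sigma,1+\frac{d(3-\gamma)}{2\gamma}\Big\}.
\]
The second kernel lies in $L^{\gamma'}$, so it contributes at most $C\|f\|_{L^\gamma}\le C\|g\|_{L^2}$. For the first, let $p=\frac{d(3-\gamma)}{\gamma(\sigma'-1)}$. By ($\mathcal A$1) and ($\mathcal A$2), $2\le p<\infty$, and $p\le6$ if $d=3$. The H\"older, Hardy--Littlewood--Sobolev and Gagliardo--Nirenberg inequalities give
\[
\big\|Z^{1/\gamma}\Lambda^{1-\sigma'}(Z^{(2-\gamma)/\gamma}\tilde g)\big\|_{L^2}\le C\|Z\|_{L^p}^{\frac{3-\gamma}\gamma}\|g\|_{L^2}\le CH^{\frac{d(3-\gamma)}{2\gamma}-(\sigma'-1)}\|g\|_{L^2}.
\]
The exponent of $H$ is at most $\beta$ by \eqref{beta}.
\end{proof}

The kernel $K_{>r}$ is bounded with all its derivatives, and the remainder is $O(r^\e)$ by (ii). Hence $W(\rho)$ and $\la B(\rho),\varphi\ra$ are continuous under narrow convergence of densities bounded in $L^\gamma$.

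\subsection{Subsolutions}
\begin{definition}
A \emph{subsolution} $z=(\rho,m,\Pi)$ on a time interval consists of a weakly continuous family of states $(\rho,m)(t)$ and of symmetric matrix-valued measures $\Pi(t)$, weakly measurable and bounded in $t$, such that
\begin{equation}\label{sub}
\pa_t\rho+\nabla\cdot m=0,\qquad \pa_tm+\nabla\cdot\Pi=B(\rho),
\end{equation}
\begin{equation}\label{cone}
\Pi\ge\frac{m\otimes m}\rho+\rho^\gamma\I .
\end{equation}
Its total energy is
\[
\cE(t)=\frac12\int\tr\Pi(t)+\Big(\frac1{\gamma-1}-\frac d2\Big)\int\rho(t)^\gamma+W(\rho(t)).
\]
\end{definition}

The coefficient of $\int\rho^\gamma$ is nonnegative by ($\mathcal A$2). We write $E(z(t))=E(\rho(t),m(t))$. Then $E(z(t))\le\cE(t)$ for a.e.\ $t$, and if equality holds a.e., then $(\rho,m)$ is a weak solution. The function $E(z(t))$ is lower semicontinuous. So if $\cE\le E_0$ a.e., then $E(z(t))\le E_0$ for \emph{every} $t$. Subsolutions can be concatenated in time.

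\begin{lemma}\label{compact}
Let $(\rho_j,m_j,\Pi_j)$ satisfy \eqref{cone} on $[0,T]$, where $(\rho_j,m_j)(t)$ are states and $E_c$ and $\int\tr\Pi_j$ are uniformly bounded. Suppose that \eqref{sub}, tested with a fixed function in $C_c^\infty(\R^d)$ and integrated over $[0,t]$ with a fixed initial state, holds up to an error that tends to zero uniformly in $t$. Suppose also that $\cE_j\le e+o(1)$ a.e., with $e\in L^\infty(0,T)$. Then a subsequence converges weakly to a subsolution with that initial state and with $\cE\le e$ a.e.
\end{lemma}

\begin{proof}
By the Arzel\`a--Ascoli argument, a subsequence of $(\rho_j,m_j)(t)$ converges weakly for every $t$ to a weakly continuous limit, and $\Pi_j$ converges weakly-$*$. Since $\|m_j\|_{L^1}\le C$, the continuity equation shows that no mass escapes to infinity. Thus $W(\rho_j(t))$ and $B(\rho_j(t))$ converge. Condition \eqref{cone} and the energy bound pass to the limit by convexity and lower semicontinuity.
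\end{proof}

The next lemma is deduced from \cite{BFH} in Appendix \ref{appB}.

\begin{lemma}\label{exist}
Every state $(\rho_0,m_0)$ is the initial state of a subsolution on $[0,1]$ with $\cE\le E(\rho_0,m_0)$.
\end{lemma}

We use two operations on subsolutions. The first is translation along a path $y(t)$:
\begin{equation}\label{gal}
\big(\tau_y\rho,\ \tau_y(m+\rho\dot y),\ \tau_y(\Pi+m\otimes\dot y+\dot y\otimes m+\rho\,\dot y\otimes\dot y)\big).
\end{equation}
This triple satisfies \eqref{cone}, and it satisfies \eqref{sub} with the additional force $\ddot y\,\tau_y\rho$. Both $E$ and $\cE$ increase by $\dot y\cdot\int m+\frac M2|\dot y|^2$.

The second operation is averaging. Let $(\rho_a,m_a,\Pi_a)$ satisfy \eqref{cone}, where $a$ is a random index, and let $a'$ be an independent copy of $a$. Put $\bar\rho=\E\rho_a$ and $\bar m=\E m_a$. The quantity $x^\gamma-y^\gamma-\gamma y^{\gamma-1}(x-y)$ is convex in $x$ and comparable to $(x^{\gamma/2}-y^{\gamma/2})^2$. Jensen's inequality therefore gives
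\begin{equation}\label{mix1}
\E\Pi_a\ge\frac{\bar m\otimes\bar m}{\bar\rho}+(\bar\rho^\gamma+\cR)\I,\qquad \cR:=\E\rho_a^\gamma-\bar\rho^\gamma\ge c\,\E(n_a-\bar\rho^{\gamma/2})^2\ge\frac c2\,\E(n_a-n_{a'})^2,
\end{equation}
\begin{equation}\label{mix2}
(\bar\rho^{\gamma/2}-\xi)^2\le C\,\E(n_a-\xi)^2\qquad\text{for all }\xi\ge0 .
\end{equation}
For each of the quadratic maps $\mathcal Q=W,B,S$ we have
\begin{equation}\label{mix3}
\E\mathcal Q(\rho_a)=\mathcal Q(\bar\rho)+\tfrac12\E\mathcal Q(\rho_a-\rho_{a'}).
\end{equation}

Finally, we quote the convex integration theorem of \cite{DS} in its variable-density form; see \cite{CVY,DSW}.

\begin{lemma}\label{ci}
Let $\mathcal O\subset\R^d\times\R$ be a bounded open box, $d\ge2$. Let $\rho>0$, $m$ and $\Pi$ be continuous on $\overline{\mathcal O}$, with $\Pi-m\otimes m/\rho-\rho^\gamma\I$ positive definite. Then there are a bounded vector field $w$ and a bounded symmetric trace-free matrix field $U$, both vanishing outside $\mathcal O$, such that $\nabla\cdot w=0$ and $\pa_tw+\nabla\cdot U=0$ in $\mathcal D'(\R^{d+1})$, and
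\[
\frac{(m+w)\otimes(m+w)}\rho+\rho^\gamma\I=\Pi+U\quad\text{a.e.\ in }\mathcal O .
\]
\end{lemma}

\section{Propagation of an energy deficit}\label{sec3}

The following proposition creates a deficit from the time $t_0$ on, while keeping almost all of the deficit that was already present at later times.

\begin{proposition}\label{key}
For every $E_0$ there is $T=T(M,E_0)\in(0,1]$ with the following property. Let $0\le t_0<T$, and let $z$ be a subsolution on $[t_0,T]$ with $\cE\le E_0$ and $E(z(t_0))<E_0$. Then for every $w_*\in(\frac12,1)$ there are $\fs>0$ and a subsolution $z'$ on $[t_0,T]$, with the same state at $t_0$, whose total energy satisfies
\[
E_0-\cE'(t)\ge w_*\big(E_0-\cE(t)\big)+\fs\qquad\text{for a.e. }t .
\]
\end{proposition}

In the proof we take $t_0=0$, since only an upper bound for the length of the interval is used. The parameters are chosen in the following order: large constants $N$ and $A$, then $T$, then a small speed $v_0\le1$, a small weight $\mu_0$, a small radius $\kappa\le\min\{v_0,T\}$, and a time step $h$. Only $v_0,\mu_0,\kappa,h$ may depend on $z$ and $w_*$. The symbol $o(1)$ refers to the limit $\kappa\to0$, with $h$ sufficiently small in terms of $\kappa$.

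\subsection{The approximation scheme}
Let $\nu(\eta)=c|\eta|^{\delta-d}\la\eta\ra^{-3-\delta}$, normalized to be a probability density. It is even and has a finite second moment. Moreover,
\begin{equation}\label{nu}
\omega_r\le C\nu_r,\qquad \nu_r*\omega_{r'}\le C\nu_r\quad\text{for }r'\le r .
\end{equation}
To check the second bound, take $r=1$. The part of $\int\nu(y)\omega_{r'}(x-y)dy$ with $|y|\ge|x|/2$ is at most $C\nu(x)$. The other part vanishes unless $|x|\le8r'$, and is then at most $C|x|^{-d}\int_{|y|<|x|}\nu\le C\nu(x)$.

\subsubsection{Configurations}
A configuration consists of a speed $v$, the \emph{main phase} $z$ with weight $w_0$, and finitely many \emph{generations} $\alpha$ with weights $w_\alpha>0$, where $w_0+\sum_\alpha w_\alpha=1$. A generation has a birth time $t_\alpha$, a radius
\[
r_\alpha(t)=\kappa+v(t-t_\alpha),
\]
and a \emph{carrier} $z^\alpha$. The carrier is a subsolution on $[t_\alpha,T]$ with total energy at most $e_\alpha:=E(z^\alpha(t_\alpha))$.

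A random \emph{phase} $z_a$ is chosen as follows. With probability $w_0$ it is $z$; we then set $r_a=\infty$ and $\eta=0$. With probability $w_\alpha$ it belongs to generation $\alpha$. In that case we choose $z^\alpha$ or $z$ with probability $\frac12$ each, draw $\eta$ from $\nu$, apply \eqref{gal} with $y(t)=r_\alpha(t)\eta$, and set $r_a=r_\alpha$. Every phase is a subsolution, because $\ddot y=0$.

For two independent phases we write
\[
f=\rho_a-\rho_{a'},\qquad r=\min\{r_a,r_{a'}\}.
\]
Either $r\le2T$, or both phases are the main phase; such pairs contribute zero to all the averages below. We denote by $\E'$ the average in $a'$ alone, and put
\[
F_a=-\lambda\,\E'[\nabla K_{>r}*f],\qquad k_a=A\,\E'[(v/r)^\beta].
\]
The rate $k_a$ is the same for all phases of one generation. We measure the variance of a generation by
\[
V_\alpha=\sup_{|y|\le r_\alpha}\|\tau_yn^\alpha-n\|_{L^2}^2 ,
\]
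where $n^\alpha$ and $n$ belong to $z^\alpha$ and $z$. By the triangle inequality, for $|y|\le r_\alpha$ and for $a$ in generation $\alpha$,
\begin{equation}\label{V1}
\|\tau_yn-n\|_{L^2}+\|\tau_yn^\alpha-n^\alpha\|_{L^2}\le4V_\alpha^{1/2},\qquad \|n_a-n\|_{L^2}\le C\la\eta\ra V_\alpha^{1/2}.
\end{equation}
Conversely,
\begin{equation}\label{V2}
V_\alpha\le C\,\E\big[\|n_a-n_{a'}\|_{L^2}^2\ \big|\ a,a'\text{ in generation }\alpha\big].
\end{equation}
Indeed, $D(y)=\|\tau_yn^\alpha-n\|_{L^2}$ satisfies $D(y)\le D(y+y_1-y_2)+D(y_1)+D(y_2)$. Averaging over $y_1,y_2\in B_{r_\alpha}$ gives $V_\alpha\le C\fint_{B_{3r_\alpha}}D^2$, and \eqref{V2} follows because $\nu*\nu\ge c$ on $B_3$.

\subsubsection{Births}
A \emph{birth of size $\theta$} is the following instantaneous operation. We remove a collection of phases of total weight $\theta$ and form the average of their states. By Lemma \ref{exist} we start a carrier from this average. We remove a further weight $\theta$ from the main phase, and we create a generation of weight $2\theta$ with the new carrier.

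At $t=0$ we set $v=v_0$ and perform a birth of size $\mu_0/2$ out of the main phase. This begins the first \emph{epoch}. We denote by $\mu$ the weight at birth of the generation that begins the current epoch. At each time $t_j=jh$, $j\ge0$, we apply two rules in turn.
\begin{enumerate}
\item[(R1)] \emph{Collapse.} As long as $\max_\alpha V_\alpha>Nv^2$, choose a maximizing $\alpha$ and perform a birth out of the whole generation $\alpha$. Whenever the sizes of these births in the current epoch add up to at least $\mu$, perform one birth out of all generations together, and give the new generation the speed $2v$. This begins a new epoch, with $2v$ in place of $v$.
\item[(R2)] \emph{Recoil.} Take the fraction $hk_a$ of every phase, change its momentum to $m_a+\rho_aF_a/k_a$, and perform one birth out of all this material.
\end{enumerate}
Between the times $t_j$ the weights are constant.

\subsection{A priori estimates}

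\begin{lemma}\label{bounds}
Let $N$ be large, $A$ large in terms of $N$, $T$ small in terms of $N$ and $A$, and $\mu_0$ small in terms of $v_0$ and $w_*$. Then the scheme is well defined, and the following statements hold.
\begin{enumerate}
\item[(i)] We have $v\le1$, and $E_c$ is bounded on all carriers by a constant depending only on $M$ and $E_0$.
\item[(ii)] In {\rm(R2)}, $\|F_a\|_{L^2(\rho_adx)}\le\la\eta\ra\,v\,k_a$.
\item[(iii)] The total weight born in an epoch is at most $18\mu$, and at most $CAT^{1-\beta}\mu$ of it is born by recoil. The total weight born in $[0,T]$ is at most $1-w_*$. In particular $w_0\ge w_*$.
\end{enumerate}
\end{lemma}

\begin{proof}
We argue by induction over the births.

(i) By ($\mathcal A$3), $E_c(z(t))\le\mathsf E_0$ for some $\mathsf E_0=\mathsf E_0(M,E_0)$. Suppose that all carriers so far had $E_c\le\mathsf E$ at birth. By ($\mathcal A$3) their energies remain bounded in terms of $\mathsf E$. By Lemma \ref{est}(ii) and the continuity equation, $W(\rho^\alpha(t))$ is then equicontinuous in $t$. Hence $E_c(z^\alpha(t))\le\mathsf E+1$ if $T$ is small in terms of $\mathsf E$.

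In every birth, at least half of the removed weight consists of translates of $z$. The Galilean velocity and the recoil velocity have norm at most $C(M)\la\eta\ra$ in $L^2(\rho_adx)$. By convexity and Young's inequality, the new carrier starts with
\[
E_c\le\tfrac34(\mathsf E+1)+\tfrac32\mathsf E_0+C(M).
\]
This is at most $\mathsf E$ if $\mathsf E$ is large in terms of $M$ and $\mathsf E_0$ only. This choice fixes all the constants $c,C$ below. In particular $V_\alpha\le C$. If $N\ge4C$, a collapse can occur only when $v\le\frac12$, and so $v\le1$ always.

(ii) After (R1), all $V_\alpha$ are at most $Nv^2$. By \eqref{V1}, Lemma \ref{est}(iv) applies to $\rho_a$ and $\rho_{a'}$ with $H=4N^{1/2}v/r$. Here $H\ge1$, because $r\le2v$. Thus
\[
\|\nabla K_{>r}*f\|_{L^2(\rho_adx)}\le CN(v/r)^\beta\big(\la\eta\ra+\la\eta'\ra\big)v .
\]
Averaging in $a'$ proves (ii) when $A\ge CN$.

(iii) A recoil birth has size $h\E k_a\le2Ah\sum_\alpha w_\alpha(v/r_\alpha)^\beta$. The weight of a generation never increases, and
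\[
\sum_jh\big(v/r_\alpha(t_j)\big)^\beta\le h\kappa^{-\beta}+\frac{T^{1-\beta}}{1-\beta}\le CT^{1-\beta}.
\]
This is where $\beta<1$ is used. Let $Z$ be the weight born so far in the current epoch. At most $CAT^{1-\beta}Z\le Z/2$ of it was born by recoil. Until the sizes of the collapses add up to $\mu$, we therefore have $Z\le\mu+2\mu+Z/2$, that is, $Z\le6\mu$. One more collapse gives $Z\le18\mu$, and the next epoch begins with weight at most $36\mu$.

Since $v\le1$, there are at most $1+\log_2(1/v_0)$ epochs. The total weight born is therefore at most $1-w_*$ if $\mu_0$ is small. Each collapse replaces a generation by a heavier one, so only finitely many collapses can occur at one time $t_j$ within one epoch. Hence (R1) terminates. Finally, $hk_a\le hA\kappa^{-\beta}<1$.
\end{proof}

The approximate subsolution is
\[
\bar\rho=\E\rho_a,\qquad\bar m=\E m_a,\qquad\bar\Pi=\E\Pi_a-\tfrac12\E S_{<r}[f].
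\]
We first record a continuity property. Between the times $t_j$, the derivatives $\pa_t\rho_a$ and $\pa_tm_a$ are divergences of measures of mass at most $C\la\eta\ra$ and $C\la\eta\ra^2$. Also $r\ge\kappa$, and (R2) moves a weight of at most $C_\kappa h$. Hence, for $\|\varphi\|_{C^1}\le1$, the quantities
\begin{equation}\label{lip}
\E\int\rho_aF_a\cdot\varphi,\qquad\E\int m_a\cdot F_a,\qquad\E\big[W^r(f)/r\big]
\end{equation}
differ on $(t_j,t_{j+1})$ by at most $C_\kappa h$ from their values just before (R2) at time $t_j$.

\begin{lemma}\label{approx}
If $T$ is small, then $(\bar\rho,\bar m,\bar\Pi)$ satisfies \eqref{cone}. It also satisfies \eqref{sub}, with the initial state of $z$, up to an error $o(1)$ in the sense of Lemma \ref{compact}.
\end{lemma}

\begin{proof}
Fix $x$, and let $\xi=\bar\rho(x)^{\gamma/2}$. By Lemma \ref{est}(i) and the symmetry between $a$ and $a'$,
\[
|\E S_{<r}[f](x)|\le CT^\e\,\E\big[\mathbf 1_{\{r<\infty\}}\,\omega_r*(n_a-\xi)^2(x)\big].
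\]
Consider first the pairs with $a$ in a generation $\alpha$. Then $r\le r_\alpha$. Averaging in $\eta$ and using the second bound in \eqref{nu}, we may drop the convolution with $\omega_r$ at the price of a constant. Consider next the pairs in which $a$ is the main phase and $a'$ is in generation $\alpha$. By the first bound in \eqref{nu}, they contribute at most $Cw_\alpha\,\nu_{r_\alpha}*(n-\xi)^2(x)$. Up to a constant, this is the contribution to $\E(n_a(x)-\xi)^2$ of the translates of $z$ in generation $\alpha$. By \eqref{mix1},
\[
|\E S_{<r}[f](x)|\le CT^\e\,\E(n_a(x)-\xi)^2\le CT^\e\cR(x),
\]
and \eqref{cone} follows for small $T$.

Between the times $t_j$, the continuity equation holds exactly, and \eqref{mix3} gives
\[
\pa_t\bar m+\nabla\cdot\bar\Pi=B(\bar\rho)+\tfrac12\E B_{>r}(f)=B(\bar\rho)-\E[\rho_aF_a].
\]
Rule (R2) adds the impulse $h\E[\rho_aF_a]$ to $\bar m$. By \eqref{lip}, this cancels the integral of the last term over the next step, up to $C_\kappa h^2$. Apart from this impulse, a birth of size $\theta$ changes $(\bar\rho,\bar m)$ only by spreading a weight $2\theta$ over the radius $\kappa$. Tested with $\varphi$, this change is at most $C\theta\kappa\|\nabla\varphi\|_{L^\infty}$. The sizes of all births add up to at most $1$, so the total error is $O(\kappa+C_\kappa h)=o(1)$.
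\end{proof}

To estimate the energy, let $d_a(t)=e_\alpha-E(z^\alpha(t))$ if the phase $a$ is a translate of the carrier $z^\alpha$. Let $d_a(t)=E_0-E(z(t))$ if it is $z$ or a translate of $z$. Then $d_a\ge0$ at every time, and $\cE_a\le E(z_a)+d_a$ a.e. Define
\begin{equation}\label{budget}
\cB=\E[E(z_a)+d_a]-\tfrac12\E W_{>r}(f)=\E[E_c(z_a)+d_a]+W(\bar\rho)+\tfrac12\E W_{<r}(f).
\end{equation}
The two expressions agree by \eqref{mix3}.

\begin{lemma}\label{energy}
Let $\fs=\frac14\mu_0\big(E_0-E(z(0))\big)$. If $N$ is large, $T$ is small and $v_0$ is small, then
\[
\cB(t)\le E_0-\fs-\mu v^2+o(1)\qquad\text{for }t\in[0,T]\setminus\{t_j\}.
\]
\end{lemma}

\begin{proof}
\emph{Step 1: the effect of a birth.} We use the second expression in \eqref{budget}, and postpone the change of momentum in (R2) to Step 2. In a birth of size $\theta$, $\E d_a$ does not increase. By Lemma \ref{est}(ii) and the smoothness of the long-range kernels, $W(\bar\rho)$ changes by $\theta\,o(1)$. Averaging the removed states decreases $\E E_c(z_a)$ by some $J\ge0$, and the new Galilean velocities increase it by at most $C\theta v^2$. If whole generations are removed, then \eqref{mix1} and \eqref{V2} give $J\ge c\sum w_\alpha V_\alpha$, where the sum is over those generations.

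For the last term of \eqref{budget}, we use
\[
|W_{<r}(f)|\le CT^\e\big(\|n_a-n\|_{L^2}^2+\|n_{a'}-n\|_{L^2}^2\big).
\]
Consider any birth but the first. By \eqref{mix2} and \eqref{V1}, the variance $V$ of the new generation is at most $C\min_\alpha V_\alpha$ plus $C$ times the mean of $\|n_a-n\|_{L^2}^2$ over the removed phases. Only pairs involving a removed or a new phase change. Therefore
\begin{equation}\label{jump}
\Delta\cB\le-J+C\theta v^2+CT^\e\Theta+\theta\,o(1),\qquad \Theta=\theta\max_\alpha V_\alpha .
\end{equation}
If all generations are removed together, \eqref{jump} also holds with $\Theta=\sum_\alpha w_\alpha V_\alpha$.

Take $N$ large and $T$ small. Up to the term $\theta\,o(1)$, a collapse of size $\theta$ then lowers $\cB$ by at least $cN\theta v^2$. The birth that begins a new epoch raises $\cB$ by at most $C\mu v^2$, where $\mu$ and $v$ refer to the epoch that has just ended.

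\emph{Step 2: recoil and free motion.} Between the times $t_j$, the quantity $\E[E(z_a)+d_a]$ is constant, because $\nu$ is even. The first expression in \eqref{budget} and the continuity equations give
\[
\frac{d\cB}{dt}=-\E\int m_a\cdot F_a+\frac v2\,\E\big[W^r(f)/r\big].
\]
The change of momentum in (R2) adds
\[
h\,\E\int m_a\cdot F_a+\frac h2\,\E\big[k_a^{-1}\|F_a\|^2_{L^2(\rho_adx)}\big]
\]
to $\E E_c(z_a)$. By \eqref{lip}, the terms containing $m_a\cdot F_a$ cancel over one step, up to $C_\kappa h^2$. By Lemma \ref{bounds}(ii), the last term is at most $C\theta v^2$, where $\theta=h\E k_a$. Together with \eqref{jump}, a recoil birth thus costs at most $CN\theta v^2+\theta\,o(1)$.

By Lemma \ref{est}(ii) and \eqref{V1}, just before (R2) we have
\[
\E\big[|W^r(f)|/r\big]\le CNv^2\sum_\alpha w_\alpha r_\alpha^{\e-1}.
\]
Also $\sum_jhv\,r_\alpha(t_j)^{\e-1}\le CT^\e$. By Lemma \ref{bounds}(iii), recoil and free motion increase $\cB$ during one epoch by at most
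\[
CN\big(AT^{1-\beta}+T^\e\big)\mu v^2+o(1)\le\mu v^2+o(1),
\]
if $T$ is small.

\emph{Step 3: induction over epochs.} We claim that
\begin{equation}\label{inv}
\cB\le E_0-\fs-2\mu v^2+o(1)\qquad\text{at the beginning of each epoch.}
\end{equation}
The first birth replaces $d_a=E_0-E(z(0))$ by $0$ on a weight $\mu_0/2$. It leaves $r=\kappa$, so $\E W_{<r}(f)=o(1)$. Thus $\cB\le E_0-2\fs+C\mu_0v_0^2+o(1)$. This gives \eqref{inv} if $v_0^2$ is small compared with $E_0-E(z(0))$, a condition that does not involve $\mu_0$.

By Steps 1 and 2, from the beginning of one epoch to the beginning of the next, $\cB$ decreases by at least $(cN-C)\mu v^2-o(1)$. The new value of $2\mu v^2$ is at most $288$ times the old value of $\mu v^2$. So \eqref{inv} propagates if $N$ is large. The number of epochs is bounded independently of $\kappa$ and $h$, so the errors remain $o(1)$. The lemma follows from \eqref{inv} and Steps 1 and 2.
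\end{proof}

\subsection{Proof of Proposition \ref{key}}
Let $\bar\cE$ be the total energy of $(\bar\rho,\bar m,\bar\Pi)$. We use $\bar\rho^\gamma\le\E\rho_a^\gamma$, \eqref{mix3}, and the identity $\cE=E(z)+d_a-(E_0-\cE)$ for the main phase. They give, for a.e.\ $t$,
\[
\bar\cE\le\cB-w_0(E_0-\cE)-\tfrac12\E\Big[W_{<r}(f)+\tfrac12\int\tr S_{<r}[f]\Big].
\]
Just after (R2), all $V_\alpha$ are at most $CNv^2$. By Lemma \ref{est}(ii), the last term is then at most $CNT^\e\mu v^2\le\mu v^2$ in absolute value. During the next step it changes by $o(1)$. Indeed, the scales below $\kappa$ contribute $O(\kappa^\e)$, and by the trace formula in Lemma \ref{stress} the other scales give a quadratic form in $f$ with a smooth kernel. Lemma \ref{energy} now yields
\[
\bar\cE(t)\le E_0-w_*\big(E_0-\cE(t)\big)-\fs+o(1).
\]
We let $\kappa\to0$ and apply Lemmas \ref{approx} and \ref{compact}. \qed

\section{Construction of weak solutions}\label{sec4}

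\subsection{From a positive deficit to a solution}

\begin{proposition}\label{real}
Let $z$ be a subsolution on $[0,T]$, $T\le1$, with $\cE(t)\le E_0-\fs(t)$ a.e., where $\fs$ is positive and nondecreasing on $(0,T]$. Then there is a weak solution on $[0,T/2]$ with the same initial state and with $E\le E_0$ at all times.
\end{proposition}

An ordinary mollification would leave an error stress of no definite sign. We use instead a heavy-tailed cloud of translates that spreads with positive acceleration. The acceleration produces a pressure that is positive everywhere. The parameters in this proof are independent of those in Section \ref{sec3}.

\begin{proof}
\emph{Step 1: the cloud.} Let $\psi(y)=\la y\ra^{\sigma-2d}$, and let $\zeta(y)=c\la y\ra^{\sigma-2d-2}$ be a probability density. It has a finite second moment, and $y\zeta=-c_1\nabla\psi$ with $c_1>0$.

Let $A\ge1$ be a constant to be fixed in Step 2. Choose $F(t)=e^{\sqrt A\,t}F_0(t)$, where $F_0(0)=F_0'(0)=0$ and $F_0''$ is continuous, positive for $t>0$, and small. We arrange that $F,F',F''\le\frac12$. We can also make $F$ smaller than any prescribed positive nondecreasing function on $(0,T]$. The function $L=F^8$ satisfies
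\[
A\le L''/L\le CF^{-2},\qquad 0<L'/L\le CF^{-1}.
\]
Let $u\ge1$ be random with $\mathbb P(u>u_0)=u_0^{-1/2}$. Set $\ell(t)=uL(t)$ until this reaches $1$. After that, continue $\ell$ as a $C^1$ function with $\ell''=A$. At a given time $t>0$ we have $\ell\ge L$, the law of $\ell$ has density $\frac12L^{1/2}\ell^{-3/2}$ on $[L,1]$, and $\mathbb P(\ell>1)=L^{1/2}$. Moreover,
\begin{equation}\label{ell}
\ell\ell''\ge A\min\{1,\ell^2\},\qquad \E\big[(\ell')^2+\ell\ell''\big]\le CA^2\Big(F^{-2}F^4+\int_0^tF^{-2}\,d(F^4)\Big)\le CA^2F^2 .
\end{equation}

Apply \eqref{gal} with $y=\ell\eta$, where $\eta$ has law $\zeta$ and is independent of $u$, and denote the result by $(\rho_a,m_a,\Pi_a)$. The law of $y$ has density $k=\E\zeta_\ell$. The mean additional force is
\[
\E[\ell''\eta\rho_a]=-\nabla Q,\qquad Q=c_1\E[\ell\ell''\psi_\ell]*\rho .
\]
With $f=\rho_a-\rho_{a'}$, put
\[
\bar\rho=k*\rho,\qquad\bar m=\E m_a,\qquad\bar\Pi=\E\Pi_a+Q\I-\tfrac12\E S[f].
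\]
By \eqref{mix3}, this triple satisfies \eqref{sub}. It has the initial state of $z$.

\emph{Step 2: positivity.} We claim that, for a suitable $A$ independent of $F_0$,
\begin{equation}\label{strict}
\bar\Pi\ge\frac{\bar m\otimes\bar m}{\bar\rho}+(\bar\rho^\gamma+q)\I,\qquad q=cL^{1/2}\psi*\rho>0 .
\end{equation}
For $s\le\frac18$ let $j_s(y)=\int\min\{1,|y-y'|/s\}\,k(y')dy'$. The law of $\ell$ gives
\[
j_s(y)\le\min\{1,|y|/s\}+C(L/s)^{1/2},\qquad \int j_sk\le C(L/s)^{1/2}.
\]
We first show that
\begin{equation}\label{kernel}
(j_sk)*\omega_s\le Ck .
\end{equation}
The function $k$ is radially decreasing and $k(x/2)\le Ck(x)$. So the region $|y|\ge|x|/2$ contributes at most $Ck(x)$ to the convolution at $x$. The other region is empty unless $|x|\le8s$, and then it contributes at most $C|x|^{-d}\int_{|y|<|x|}j_sk$. If $|x|\le L$, this is at most $Ck(0)\le Ck(x)$. If $L\le|x|\le8s$, it is at most $C|x|^{-d}(L/|x|)^{1/2}\le Ck(x)$. This proves \eqref{kernel}.

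Fix $x$. Let $\xi=\bar\rho(x)^{\gamma/2}$ and $\Sigma=(n_a-\xi)^2+(n_{a'}-\xi)^2$. By \eqref{kernel} and \eqref{mix1},
\begin{equation}\label{var}
\E\big[\min\{1,|y-y'|/s\}\,\omega_s*\Sigma(x)\big]\le C\,k*(n-\xi)^2(x)\le C\cR(x).
\end{equation}
Apply \eqref{cancel} with $h_1=\rho_a-c_0$ and $h_2=\rho_{a'}-c_0$, where $c_0=Y_s(\rho_a)(x)$. Write $h_1$ and $h_2$ as averages of differences of densities at two points of $B_{4s}(x)$. The argument for \eqref{holder} then gives $Y_s(|h_1|+|h_2|)(x)\le Cs^{-b}(\omega_s*\Sigma(x))^{1/2}$. By Lemma \ref{est}(i), $X_s(f)(x)$ has the same bound. Hence \eqref{var} gives, for $s_0\le\frac18$,
\[
|\E S_{<s_0}[f]|\le Cs_0^\e\,\cR .
\]

For $s\ge s_0$ we use \eqref{cancel} with $h_1=\rho_a$ and $h_2=\rho_{a'}$, and we split the integral in $X_s(f)$ at the radius $s_0$. Write $\varrho=\rho_a+\rho_{a'}$. Integration in $s$ gives
\begin{align*}
|S_{>s_0}[f]|&\le C_{s_0}\min\{1,|y-y'|/s_0\}\Big[(\omega_{s_0}*\Sigma)^{1/2}\,\big(\la\cdot\ra^{\sigma-1-d}*\varrho\big)+\psi*\varrho\Big]\\
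&\le\min\{1,|y-y'|/s_0\}\Big[s_0^\e\,\omega_{s_0}*\Sigma+C_{s_0}\,\psi*\varrho\Big]
\end{align*}
at the point $x$. The second line uses the Cauchy--Schwarz inequality and $\la\cdot\ra^{2(\sigma-1-d)}\le\psi$, which holds because $\sigma\le2$. The first term is controlled by \eqref{var}. The mean of the second is at most
\[
C_{s_0}\,\E\big[\big((\min\{1,|\cdot|\}+L^{1/2})\zeta_\ell\big)*\psi\big]*\rho .
\]
The kernel inside this expectation is at most $C\psi_\ell$ if $\ell\ge1$, and at most $C(\ell+L^{1/2})\psi$ if $\ell\le1$. Furthermore,
\[
\E\big[(\ell+L^{1/2})\mathbf 1_{\{\ell\le1\}}\big]\psi\le CL^{1/2}\psi\le C\,\E\big[\ell^2\psi_\ell\mathbf 1_{\{1/2\le\ell\le1\}}\big].
\]
By \eqref{ell}, we conclude that $Q\ge cL^{1/2}\psi*\rho$ and
\[
|\E S[f]|\le Cs_0^\e\,\cR+C_{s_0}A^{-1}Q .
\]
Choose $s_0$ small and then $A$ large. Now \eqref{strict} follows from \eqref{mix1}.

\emph{Step 3: energy and spatial regularity.} By Jensen's inequality and \eqref{mix3},
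\[
\bar\cE\le\cE+C\,\E\big[(\ell')^2+\ell\ell''\big]+C\,\E\big[|W(f)|+\|S[f]\|_{L^1}\big].
\]
By \eqref{ell} and Lemma \ref{est}(iii), the last two terms are bounded by a function of $F(t)$ that tends to zero with $F(t)$. We choose $F$ so small that $\bar\cE\le E_0-\fs/2$.

Below, $C(t)$ denotes a finite nonincreasing function of $t>0$. Since $\ell\ge L$, each spatial derivative of $\bar\rho$, $\bar m$ and $\bar\Pi$ is bounded by some $C(t)$ in $L^1\cap L^\infty$. For the nonlocal term this follows from $\frac12\E S[f]=k*S[\rho]-S[\bar\rho]$, Lemma \ref{est}(iii) and translation invariance. Lemma \ref{stress} also gives, for any $g\in L^1\cap L^\infty$,
\begin{equation}\label{crude}
|S[g]|\le C\|g\|_{L^1\cap L^\infty}\,\big(\psi+|\cdot|^{1-d}\mathbf 1_{B_1}\big)*|g| .
\end{equation}
We have $\zeta_\ell\le C(L^{-d}+\ell^{d-\sigma})\psi$ and $\E\ell^2\le C(t)$, so $k\le C(t)\psi$. Since $\psi*\psi\le C\psi$, it follows that
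\begin{equation}\label{byq}
\bar\rho^\gamma+|S[\bar\rho]|+\big(\psi+|\cdot|^{1-d}\mathbf 1_{B_1}\big)*\bar\rho\le C(t)\,q .
\end{equation}

\emph{Step 4: regularity in time.} We use the same device in the time variable. Let $\phi\in C_c^\infty(-1,1)$ be an even probability density, and let $\Psi(\upsilon)=\int_\upsilon^1\upsilon'\phi(\upsilon')d\upsilon'\ge0$. Let $h(0)=h'(0)=0$, with $h''$ continuous, nondecreasing, positive for $t>0$, and at most $\frac12$. Then $h\le h'\le h''$ and $h\le t/2$. Put $\theta_\upsilon(t)=t+\upsilon h(t)$. For $t\le T/2$ define
\[
\tilde\rho=\int\phi\,\bar\rho(\theta_\upsilon)\,d\upsilon,\qquad \tilde m=\int\phi\,\theta_\upsilon'\,\bar m(\theta_\upsilon)\,d\upsilon,
\]
\[
\tilde\Pi=S[\tilde\rho]+\int\big((\theta_\upsilon')^2\phi+hh''\Psi\big)\big(\bar\Pi-S[\bar\rho]\big)(\theta_\upsilon)\,d\upsilon .
\]
Integration by parts gives $\int\upsilon\phi\,\bar m(\theta_\upsilon)d\upsilon=h\int\Psi\,\pa_t\bar m(\theta_\upsilon)d\upsilon$. Hence the new triple satisfies \eqref{sub}, with the same initial state. It is continuous on $\R^d\times(0,T/2]$, and $\tilde\rho>0$ there.

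The continuity equation gives $\|\bar\rho(\theta_\upsilon)-\bar\rho(\theta_{\upsilon'})\|_{L^1\cap L^\infty}\le C(t)h$. Let $\tilde q=\int\phi\,q(\theta_\upsilon)d\upsilon$. By \eqref{mix3}, \eqref{crude} and \eqref{byq}, the terms containing $S$ in $\tilde\Pi$ add up to at most $C(t)h''\tilde q$ in norm. By \eqref{strict}, \eqref{byq} and Jensen's inequality,
\[
\tilde\Pi\ge\frac{\tilde m\otimes\tilde m}{\tilde\rho}+\big(\tilde\rho^\gamma+(1-C(t)h'')\tilde q\big)\I,\qquad \tilde\cE(t)\le E_0-\tfrac12\fs(t/2)+C(t)h'' .
\]
We choose $h''$ so small that \eqref{cone} holds strictly and $\tilde\cE\le E_0$.

\emph{Step 5: convex integration.} Up to a null set, divide $\R^d\times(0,T/2)$ into countably many boxes whose closures lie in $\{t>0\}$. Apply Lemma \ref{ci} in each box, and let $(w,U)$ be the sum of the resulting fields. Since $U$ is trace-free,
\[
\frac{|\tilde m+w|^2}{\tilde\rho}+d\tilde\rho^\gamma=\tr\tilde\Pi\quad\text{a.e.}
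\]
In particular $|U|\le C\tr\tilde\Pi$ and $|w|\le2(\tilde\rho\tr\tilde\Pi)^{1/2}$. The sum therefore converges in $L^1(\R^{d+1})$, and $\nabla\cdot w=0$ and $\pa_tw+\nabla\cdot U=0$ hold on all of $\R^{d+1}$. Thus $(\tilde\rho,\tilde m+w)$ solves \eqref{ER} with the given initial state, and its energy equals $\tilde\cE(t)\le E_0$ for a.e.\ $t$. By the equation, the momentum has a weakly continuous representative. For this representative, $E\le E_0$ at all times by lower semicontinuity.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Let $E_0=E(\rho_0,m_0)$, and let $T=T(M,E_0)$ be given by Proposition \ref{key}. It suffices to show that every state with $E\le E_0$ starts a weak solution on $[0,T/2]$ with $E\le E_0$ at all times. The global solution is then obtained by concatenation.

Let $z$ be a subsolution on $[0,T]$ that starts from such a state and has $\cE\le E_0$. It exists by Lemma \ref{exist}. Put
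\[
T_*=\inf\{t\in[0,T]:E(z(t))<E_0\},
\]
with $T_*=T$ if the set is empty. On $[0,T_*)$ we have $E(z(t))=E_0\ge\cE(t)$ a.e., so $z$ is a weak solution there. If $T_*\ge T/2$, we are done.

Otherwise, choose a nonincreasing sequence $t_j\to T_*$ with $t_j<T$ and $E(z(t_j))<E_0$. Starting from $z^0=z$, we define subsolutions $z^j$ that agree with $z$ on $[0,t_j]$. Given $z^{j-1}$, its state at $t_j$ is that of $z$. We apply Proposition \ref{key} to $z^{j-1}$ on $[t_j,T]$, with $w_*=1-2^{-j-1}$, and concatenate the result with $z|_{[0,t_j]}$. This gives $z^j$ and a number $\fs_j>0$. Since $\prod_{j\ge1}(1-2^{-j-1})\ge\frac12$, the total energies satisfy $\cE^j\le E_0$ and
\[
\cE^j\le E_0-\tfrac12\fs_i\quad\text{a.e.\ on }[t_i,T],\qquad\text{for all }i\le j .
\]
By Lemma \ref{compact}, a subsequence converges to a subsolution that agrees with $z$ on $[0,T_*]$ and satisfies this bound for every $i$. Its deficit is bounded below by a positive nondecreasing function on $(T_*,T]$. Proposition \ref{real}, applied on $[T_*,T]$, continues $z|_{[0,T_*]}$ as a weak solution with $E\le E_0$ up to the time $(T+T_*)/2\ge T/2$. \qed

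\subsection{Proof of Corollary \ref{stars}}
Existence is Theorem \ref{main}. The stability argument is that of \cite{Rein}, and it rests on two known facts. First, $\rho_*$ is the unique minimizer of $E(\cdot,0)$ with mass $M$, up to translations \cite{LY}. Second, after translations every minimizing sequence has a subsequence that converges to a minimizer weakly in $L^\gamma$, with convergence of $W$ \cite{Rein}. The $L^\gamma$ norms then converge as well, so the convergence is strong.

Suppose that the assertion fails. Then there are admissible solutions $(\rho_j,m_j)$ and times $t_j$ at which the estimate is violated, while $\|\rho_j(0)-\rho_*\|_{L^\gamma}$ and the initial kinetic energies tend to zero. The initial energies tend to $E(\rho_*,0)$. By admissibility, $\rho_j(t_j)$ is a minimizing sequence, and the kinetic energies at the times $t_j$ tend to zero. This contradicts the two facts above. \qed

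\appendix

\section{Proof of Lemma \ref{stress}}\label{appA}
The construction is a symmetric variant of Bogovski\u\i's formula. By scaling we may take $s=1$. For a test field $\varphi$ let
\[
P(x,x')=\big(\varphi(x)-\varphi(x')\big)\cdot(x-x')=\int_0^1\nabla\varphi\big(x+u(x'-x)\big):(x'-x)\otimes(x'-x)\,du .
\]
Write $e=x-x'$ and $\nabla G(e)=G_\sharp(e)e$, where $G_\sharp\in C_c^\infty(B_1)$ is radial. Then
\[
\la B^1(f),\varphi\ra=\frac\lambda2\iint G_\sharp(e)P(x,x')f(x)f(x')\,dx\,dx' .
\]
Let $\chi$ be a fixed smooth probability density supported in $B_1$, translated to the midpoint of $x$ and $x'$. Direct differentiation gives
\[
-e\cdot\nabla_w\big[P(x,w)-P(x',w)\big]=P(x,x')+\nabla\varphi(w):e\otimes e .
\]
Hence
\[
P(x,x')=\int\big[P(x,w)-P(x',w)\big]\,e\cdot\nabla\chi(w)\,dw-\int\chi\,\nabla\varphi:e\otimes e\,dw .
\]
The two terms in the bracket contribute equally to $\la B^1(f),\varphi\ra$, as one sees by exchanging $x$ and $x'$. In $P(x,w)$ we use the line integral above and substitute $p=x+u(w-x)$ and $t=1/u$. This gives $\la B^1(f),\varphi\ra=-\int S^1[f]:\nabla\varphi\,dp$, where
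\[
S^1[f](p)=\iint\mathcal T(p;x,x')f(x)f(x')\,dx\,dx',
\]
\[
\mathcal T=\lambda G_\sharp(e)\Big[\frac12\chi(p)\,e\otimes e-(p-x)\otimes(p-x)\int_1^\infty(e\cdot\nabla\chi)\big(x+t(p-x)\big)\,t^d\,dt\Big].
\]
The matrix $\mathcal T$ is symmetric, is invariant under simultaneous translations, and vanishes unless $x,x'\in B_3(p)$. The integral in $t$ extends only over $t\le2/|p-x|$. The dependence on $x'$ is only through $e$ and the centre of $\chi$. Therefore
\[
|\mathcal T|+|\nabla_{x'}\mathcal T|\le C|p-x|^{1-d}.
\]
This gives $|S^1[f]|\le CX_1(f)Y_1(f)$, which implies \eqref{cancel} for $|y|\ge1$. For $|y|\le1$, write $f(x')=h_1(x')-h_1(x'-y)$, move the difference onto $\mathcal T$, and use the bound for $\nabla_{x'}\mathcal T$. The identities above hold for every smooth $\varphi$ at fixed $x,x'$. Taking $\varphi(x)=x$ gives the trace formula. \qed

\section{Proof of Lemma \ref{exist}}\label{appB}
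Consider first the equations without force. On a torus of dimension $2$ or $3$, every finite-energy datum has a dissipative solution in the sense of \cite{BFH}. This is a weakly continuous pair $(\rho,m)$ that satisfies the continuity equation, and the momentum equation with an additional flux $\mathfrak R_v+\mathfrak R_p\I$. Here $\mathfrak R_v\ge0$ is a matrix-valued measure, $\mathfrak R_p\ge0$ is a scalar measure, and
\[
E_c(\rho,m)+\frac12\int\tr\mathfrak R_v+\frac1{\gamma-1}\int\mathfrak R_p\le E_c(\rho_0,m_0)\quad\text{for a.e. }t .
\]
Since $\frac d2\le\frac1{\gamma-1}$, it is a force-free subsolution with total energy at most $E_c(\rho_0,m_0)$. Restrict a state on $\R^d$ to large cubes, solve the periodic problems, and pass to local weak limits as in Lemma \ref{compact}. This gives a force-free subsolution on $\R^d$ with the same energy bound. Its mass is conserved because $m$ is bounded in $L^1$.

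Now fix $\kappa,h>0$. At each time $jh$, replace $m$ by $m+h\lambda\rho\nabla K_{>\kappa}*\rho$, and then follow a force-free subsolution for the time $h$. The change of momentum increases $E_c$ by $h\lambda\int m\cdot\nabla K_{>\kappa}*\rho$, and during the following step $W_{>\kappa}(\rho)$ decreases by the same amount. Both statements hold up to $C_\kappa h^2(1+E_c)$. Since $|W_{>\kappa}|\le C_\kappa$, the discrete Gr\"onwall inequality bounds $E_c$ by $C_\kappa$ on $[0,1]$. Hence the total energy, with $W_{>\kappa}$ in place of $W$, exceeds its initial value by at most $C_\kappa h$.

As $0\le K_{>\kappa}\le K$, assumption ($\mathcal A$3) now bounds $E_c$ uniformly in $\kappa$, provided that $h$ is small in terms of $\kappa$. By Lemma \ref{est}(ii), the omitted short-range energy and stress are $O(\kappa^\e)$. The impulses approximate the time integral of $B_{>\kappa}(\rho)$ up to $C_\kappa h$. We let $\kappa\to0$ with $C_\kappa h\to0$ and apply Lemma \ref{compact}. \qed

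\begin{thebibliography}{99}

\bibitem{AGT} N. J. Alves, L. Grafakos and A. E. Tzavaras, A bilinear fractional integral operator for Euler--Riesz systems, preprint (2024).

\bibitem{BM} D. W. Boutros and S. Markfelder, Non-uniqueness of global-in-time admissible weak solutions to the isentropic compressible Euler equations for a dense set of initial data, arXiv:2606.14308.

\bibitem{BFH} D. Breit, E. Feireisl and M. Hofmanov\'a, Solution semiflow to the isentropic Euler system, Arch. Ration. Mech. Anal. 235 (2020), 167--194.

\bibitem{CCCY1} J. A. Carrillo, S. R. Charles, G.-Q. G. Chen and D. Yuan, Global existence and nonlinear stability of finite-energy solutions of the compressible Euler--Riesz equations with large initial data of spherical symmetry, arXiv:2502.13094.

\bibitem{CCCY2} J. A. Carrillo, S. R. Charles, G.-Q. G. Chen and D. Yuan, Nonlinear stability and instability of finite-energy solutions of the compressible Euler--Riesz equations with general pressure laws, arXiv:2607.26782.

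\bibitem{Cha} N. Chaudhuri, Generalized solution and weak-strong uniqueness for a barotropic Euler--Riesz system, arXiv:2608.01872.

\bibitem{CHWY} G.-Q. G. Chen, L. He, Y. Wang and D. Yuan, Global solutions of the compressible Euler--Poisson equations with large initial data of spherical symmetry, Comm. Pure Appl. Math. 77 (2024), 2947--3025.

\bibitem{CVY} R. M. Chen, A. F. Vasseur and C. Yu, Global ill-posedness for a dense set of initial data to the isentropic system of gas dynamics, Adv. Math. 393 (2021), 108057.

\bibitem{CJ} Y.-P. Choi and I.-J. Jeong, On well-posedness and singularity formation for the Euler--Riesz system, J. Differential Equations 306 (2022), 296--332.

\bibitem{CJL} Y.-P. Choi, J. Jung and Y. Lee, The global Cauchy problem for the Euler--Riesz equations, Nonlinear Anal. 253 (2025); arXiv:2402.00674.

\bibitem{CJL2} Y.-P. Choi, J. Jung and Y. Lee, Global smooth solutions to the irrotational Euler--Riesz system in three dimensions, arXiv:2412.20705.

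\bibitem{DD} R. Danchin and B. Ducomet, On the global existence for the compressible Euler--Riesz system, J. Math. Fluid Mech. 24 (2022).

\bibitem{DSW} T. D\c ebiec, J. Skipper and E. Wiedemann, A general convex integration scheme for the isentropic compressible Euler equations, J. Hyperbolic Differ. Equ. 20 (2023), 95--117.

\bibitem{DS} C. De Lellis and L. Sz\'ekelyhidi Jr., On admissibility criteria for weak solutions of the Euler equations, Arch. Ration. Mech. Anal. 195 (2010), 225--260.

\bibitem{DFM} D. Donatelli, E. Feireisl and P. Marcati, Well/ill posedness for the Euler--Korteweg--Poisson system and related problems, Comm. Partial Differential Equations 40 (2015), 1314--1335.

\bibitem{Inc} \emph{Global existence of admissible weak solutions for the incompressible Euler equations}, arXiv:2612.15427.

\bibitem{Guo} Y. Guo, Smooth irrotational flows in the large to the Euler--Poisson system in $\R^{3+1}$, Comm. Math. Phys. 195 (1998), 249--265.

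\bibitem{LY} E. H. Lieb and H.-T. Yau, The Chandrasekhar theory of stellar collapse as the limit of quantum mechanics, Comm. Math. Phys. 112 (1987), 147--174.

\bibitem{Rein} G. Rein, Non-linear stability of gaseous stars, Arch. Ration. Mech. Anal. 168 (2003), 115--130.

\bibitem{SW} L. Sz\'ekelyhidi Jr. and E. Wiedemann, Young measures generated by ideal incompressible fluid flows, Arch. Ration. Mech. Anal. 206 (2012), 333--366.

\end{thebibliography}

\end{document}
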